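\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{C})}

\title{Treewidth and treeability of planar graphings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every unimodular random planar graph has invariant site percolations of density arbitrarily close to one whose clusters have bounded treewidth. Consequently, the equivalence relation of a probability-measure-preserving planar graph has an extension that is an increasing union of treeable relations. This strengthens Ishikura's soficity theorem. We then show that the relation itself need not be treeable, even when the degrees are bounded, which answers a question of Jard\'on-S\'anchez. The construction also gives a countable group that is treeable but not strongly treeable.
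\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Aldous and Lyons \cite{AL} asked whether every unimodular random graph is \textit{sofic}, that is, a local limit of finite graphs. The answer is negative in general \cite{BCLV,BCV}. For planar graphs it is positive: after the partial results of \cite{AHNR,T,CGMT,J}, this was proved in full by Ishikura \cite{I}. Xiang and Zou \cite{XZ} extended it to graphs with an excluded minor, as conjectured by Sol\'e-Pi \cite{S}. We show that planarity gives more than finite approximations. The graph itself is tree-like outside an invariant set of small density.

\begin{thm}\label{thmA}
For all $d\geq1$ and $\varepsilon>0$ there is $k=k(d,\varepsilon)$ with the following property. Every unimodular random planar graph $(\mathbb{G},o)$ has an invariant site percolation $\omega$ such that
\[
\PP(o\notin\omega)\leq\varepsilon+\PP(\deg o>d)
\]
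and the subgraph induced on $\omega$ almost surely has treewidth at most $k$.
\end{thm}

For finite planar graphs this is Baker's layering \cite{Ba}, which deletes equally spaced spheres about a fixed vertex. An infinite unimodular graph has no distinguished vertex, and in the nonamenable case the choice of one cannot be averaged out.

We prove Theorem \ref{thmA} for probability-measure-preserving (\textit{pmp}) Borel graphs, and obtain the following consequence for the equivalence relation $\cR_G$ that such a graph $G$ generates.

\begin{thm}[Corollary \ref{corA}]\label{thmA'}
If $G$ is a locally finite pmp planar graph, then $\cR_G$ has an extension that is an increasing union of treeable subrelations.
\end{thm}

This is approximate treeability in the spirit of \cite{GST}. It implies that $\cR_G$ is sofic, by \cite{EL}. It is strictly stronger than soficity, since it fails for all free actions of infinite Kazhdan groups. Our proof uses Ishikura's theorem as an input.

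\subsection{On treeability}
The natural next statement is that $\cR_G$ is itself treeable. Building on \cite{CGMT}, Jard\'on-S\'anchez \cite{J} proved this when the components of $G$ are \textit{accessible}, meaning that any two ends are separated by a bounded number of edges. He asked whether it holds for all planar Borel graphs, and the question is recorded as open in \cite{I}. The answer is no.

\begin{thm}\label{thmB}
There is a bounded-degree pmp graph $G$ on a standard probability space $(X,\mu)$ such that every component of $G$ is planar and $\cR_G$ is not $\mu$-treeable.
\end{thm}

Thus ``sofic'' cannot be replaced by ``treeable'' in \cite[Theorem 1.2]{I} or in \cite[Theorem 1.2]{XZ}. The obstruction comes from a group, which also answers \cite[Question 2.5]{AG} on whether treeability of a free action depends only on the acting group.

\begin{thm}\label{thmC}
There is a countable group $\Lambda$ that has a treeable free pmp action, but whose Bernoulli action on $[0,1]^\Lambda$ is not treeable.
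\end{thm}

For cost, the Bernoulli action was recently separated from other actions in \cite{O}; see also \cite{BGV}. We do not use those results.

\subsection{Proof strategy}
For Theorem \ref{thmA}, we approximate the graph by planar regular coverings of finite graphs. The use of planar coverings follows \cite{I}, but we build them from geodesic cycles, which do not cross \cite{HM}. A theorem of Maskit \cite{M2} places each covering in the Riemann sphere so that its deck group acts by M\"obius maps. Epstein's construction \cite{E} then gives an equivariant map to $\HH$ with uniform bounds. A hyperbolic $3$-manifold that fibers over the circle supplies an isometry-invariant random layering of $\HH$, which we pull back.

For Theorem \ref{thmB}, observe that a treeable relation has many continuous paths of $\Z_2$-valued cocycles, since the values on the edges of a treeing can be changed freely. We build a group from a chain of free groups $F_1,F_2,\dots$ whose Bernoulli action has the following property: a cocycle that is small on $F_{n+1}$ is at least twice as large on $F_n$. A continuous path cannot cross the resulting gap, so a path that stays small on $F_1$ stays small on every $F_n$. This is incompatible with a treeing. The use of a gap along a path resembles the overlap gap argument of Gamarnik and Sudan \cite{GS}. The free groups come from handlebodies glued along subsurfaces, and the planar graph lies on the boundary of the universal cover. Locally free groups that are not free have long been known among Kleinian groups \cite{M1}.

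\subsection{Related questions}
The graph in Theorem \ref{thmB} has no factor of iid rewiring tree. We do not decide whether every unimodular random planar graph has a rewiring tree when arbitrary invariant randomness is allowed, which is the planar case of \cite[Problem 1.7]{S}. Theorem \ref{thmA'} is an approximate form of that statement, and Theorem \ref{thmC} shows that the extra randomness can matter. We also leave open whether Theorem \ref{thmA} holds for every excluded minor, and whether the group in Theorem \ref{thmC} can be finitely generated.

\subsection{Organization of the paper}
Section \ref{sec2} lists the results we quote and proves two lemmas on Bernoulli actions. Section \ref{sec3} constructs planar coverings and percolations on them. Section \ref{sec4} constructs the handlebody and proves the gap for cocycles. The theorems are proved in Section \ref{sec5}.

\section*{Notations and terminology}
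Null sets are ignored. We write $G[A]$ for the subgraph induced on $A$, and $\tw G\leq k$ if every finite subgraph of $G$ has treewidth at most $k$. If a map $VG\to VG'$ has fibers of size at most $m$ and sends adjacent vertices to equal or adjacent vertices, then pulling back bags gives
\begin{equation}\label{eq:tw}
\tw G+1\leq m(\tw G'+1).
\end{equation}

A \textit{ribbon graph} is a graph with a cyclic order of the edges at each vertex. It thickens to an oriented surface. It has \textit{genus zero} if that surface does, or equivalently if the mod $2$ intersection number of any two cycles vanishes.

Groups act on probability spaces on the right. For a subset $S$ of a group, the Cayley graph has edges $\{g,gs\}$ with $s\in S$.

\section{Preliminaries}\label{sec2}

\subsection{Measured equivalence relations}
An \textit{extension} of a pmp relation is a pmp relation with a measure-preserving map to it that is bijective on each class. Graphs lift to extensions.

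\begin{dfn}
A \textit{percolation} on a pmp graph $G$ on $(X,\mu)$ is a measurable assignment, to each component, of the law of a random subset $\omega$ of that component.
\end{dfn}

Mark each vertex by itself, so that the component of a $\mu$-random point becomes a unimodular network. A percolation is then the same as a unimodular decoration of this network by a subset. The pairs $(x,\omega)$ form an extension of $\cR_G$, in which $\omega$ becomes the Borel set $\{(x,\omega)\mid x\in\omega\}$.

\begin{thm}\label{facts}
The following hold.
\begin{enumerate}
\item A Borel subrelation of a treeable relation is treeable \cite{Ga}.
\item A bounded-degree Borel graph of finite treewidth generates a treeable relation \cite{CPTT,J}.
\item A bounded-degree unimodular random planar graph has a unimodular random ribbon structure of genus zero \cite{T}.
\item A unimodular random planar graph, with any unimodular marking by a Polish space, is a local limit of finite marked graphs \textup{(\cite[Theorem 1.2]{I}; see \cite[Theorem 1.1]{XZ} for this formulation)}.
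\end{enumerate}
\end{thm}

If the graph in (iii) carries marks, we take the ribbon structure to be conditionally independent of them given the graph.

\subsection{Bernoulli actions}
Let a countable group $\Lambda$ act on $(X,\mu)=[0,1]^\Lambda$ by the shift. The restriction to a subgroup is isomorphic to the Bernoulli action of that subgroup.

A \textit{cocycle} is a measurable map $c:X\times\Lambda\to\Z_2$ with $c(x,gh)=c(x,g)+c(xg,h)$. For measurable $f:X\to\Z_2$, put $\delta f(x,g)=f(x)+f(xg)$. For $g\in\Lambda$ and finite $A\subset\Lambda$, define
\[
\|c\|_g=\mu\{x\mid c(x,g)=1\},\qquad \|c\|_A=\sum_{g\in A}\|c\|_g,\qquad |c|_A=\inf_f\|c+\delta f\|_A.
\]
All three are subadditive in $c$. Moreover $\|c\|_{gh}\leq\|c\|_g+\|c\|_h$ and $\|c\|_{g^{-1}}=\|c\|_g$.

\begin{lem}\label{kesten}
If $a,b\in\Lambda$ freely generate a free group, then $\|\delta f\|_g\leq8\|\delta f\|_{\{a,b\}}$ for all $f$ and all $g\in\Lambda$.
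\end{lem}

\begin{proof}
Regard $f$ as $\{0,1\}$-valued and let $h=f-\int f$. The representation of $\langle a,b\rangle$ on $L^2_0(X)$ is a multiple of the regular one, in which $a+a^{-1}+b+b^{-1}$ has norm $2\sqrt3$. Hence $\|\delta f\|_{\{a,b\}}\geq(4-2\sqrt3)\|h\|_2^2$, while $\|\delta f\|_g\leq4\|h\|_2^2$.
\end{proof}

Fr\k{a}czyk \cite[Theorem 1.9]{F} proved that sparse factor of iid subsets of exact groups are approximately hyperfinite. We need the case of free groups, and include a short proof.

\begin{lem}\label{sparse}
Let $F$ be free on a finite set $S$, with its Bernoulli action on $(X,\mu)$. For all $R\geq1$ and $\eta>0$ there is $p_0>0$ such that every Borel $Y$ with $\mu(Y)\leq p_0$ has a Borel subset $Y_0$ satisfying:
\begin{enumerate}
\item $\mu(Y\setminus Y_0)\leq\eta\mu(Y)$;
\item the graph on $Y_0$ joining points at word distance at most $R$ has finite components.
\end{enumerate}
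\end{lem}

\begin{proof}
Let $U\subset X$ have measure $p\in(0,1)$, and write $\mu(U\cap Us)=\theta_sp$. The entropy inequality for factors of iid on free groups (\cite{Bo}, \cite[Theorem 2.3]{GH}) states that
\[
\sum_{s\in S}I(1_U;1_{Us})\leq H(1_U),
\]
where $I$ is mutual information and $H$ is Shannon entropy. Each $I(1_U;1_{Us})$ is a sum of four nonnegative terms $\alpha\log(\alpha/\beta)-\alpha+\beta$. The term with $\alpha=\theta_sp$ and $\beta=p^2$ is at least $\theta_sp\log(1/p)-p$. Since $H(1_U)\leq p\log(1/p)+p$, the edges of the Cayley forest inside $U$ have measure
\begin{equation}\label{eq:edges}
\sum_{s}\theta_sp\leq\Bigl(1+\frac{|S|+1}{\log(1/p)}\Bigr)p.
\end{equation}

Let $U$ be the union of the infinite components of the forest induced on the $R$-neighborhood of $Y$. Then $p=\mu(U)\leq D\mu(Y)$, where $D$ is the size of an $R$-ball. If $p=0$, take $Y_0=Y$. Otherwise fix $m$, and take the Voronoi cells in $U$ of a maximal Borel family of disjoint connected $m$-element sets. The cells are connected, have at least $m$ points, and are finite by mass transport. The edges inside cells therefore have measure at least $(1-1/m)p$. By \eqref{eq:edges}, the edges between cells have measure at most
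\[
\Bigl(\frac1m+\frac{|S|+1}{\log(1/p)}\Bigr)p.
\]
Remove from $Y$ all points within distance $R$ of such an edge. This gives (i) when $m$ is large and $p_0$ is small. Two remaining points at distance at most $R$ lie in the same cell, or in the same finite component of the induced forest. This gives (ii).
\end{proof}

\section{Planar coverings and hyperbolic space}\label{sec3}

\subsection{Coverings of finite ribbon graphs}

\begin{lem}\label{cover}
For all $d$ and $r$ there is $R$ with the following property. Every finite connected ribbon graph $B$ of degree at most $d$ has a regular covering $P\to B$ of genus zero that is an isomorphism on the $r$-ball about each lift of $v$, whenever the $R$-ball about $v$ has genus zero.
\end{lem}

\begin{proof}
Put $\ell=4r+2$. Color the edges with colors $1,\dots,M$, where $M=M(d,r)$, so that distinct edges at distance at most $2\ell$ get different colors. Give an edge of color $i$ the length $1+2^{-i}$. Then two vertices joined by a path of length at most $\ell$ have a unique shortest path between them. Call a cycle of length at most $\ell$ \textit{geodesic} if it contains the shortest path between any two of its vertices. Let $\mathcal W$ be the set of geodesic cycles whose $\ell$-neighborhood has genus zero. Let $P$ be the covering corresponding to the normal closure of $\mathcal W$ in $\pi_1(B)$.

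Suppose that distinct $C,C'\in\mathcal W$ meet. Their intersection contains the shortest path between any two of its vertices, so it is a single path, possibly a vertex. Their union has genus zero, so they do not cross along that path. A lift of $C$ and a lift of $C'$ are either disjoint or meet in one lift of the path, where they again do not cross. Distinct lifts of one cycle are disjoint. The lifts generate $H_1(P;\Z_2)$, so the intersection form of $P$ vanishes.

It remains to show that closed paths in the $r$-ball about $v$ lift to closed paths. The fundamental group of this ball is generated by conjugates of cycles with at most $2r+1$ edges, and these have length at most $\ell$. If such a cycle is not geodesic, a segment of a shortest path splits it into two shorter cycles, and it is a product of conjugates of these. All lengths lie in $2^{-M}\Z$, so repeated splitting reaches geodesic cycles after at most $2^M\ell$ rounds. Each new cycle meets the one it came from. Thus all the geodesic cycles obtained lie in $\mathcal W$ if we take $R=r+(2^M\ell+3)\ell$.
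\end{proof}

\subsection{Fibered groups}
Call a countable group $\Gamma$ \textit{fragile} if for every finite $S\subset\Gamma$ and $\varepsilon>0$ there are $k$ and a left-invariant random subset $\Omega\subset\Gamma$ such that $\PP(1\in\Omega)\geq1-\varepsilon$ and the $S$-Cayley graph induced on $\Omega$ has treewidth at most $k$.

\begin{lem}\label{fragile}
The fundamental group of a closed $3$-manifold that fibers over the circle with hyperbolic surface fiber is fragile.
\end{lem}

\begin{proof}
Free groups are fragile with $\Omega=\Gamma$, because a power of a bounded-degree tree has finite treewidth. The kernel of a surjection from a surface group to $\Z$ is free. It therefore suffices to show that $\Gamma$ is fragile whenever it has a surjection $\chi:\Gamma\to\Z$ with fragile kernel $K$.

Choose $t$ with $\chi(t)=1$. Let $m=\max_{s\in S}|\chi(s)|$, and let $L$ be large. Choose a uniformly random residue class modulo $L+m$, and for $j$ in this class consider the slab $\chi^{-1}[j,j+L)$. No edge joins two different slabs.

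Fix $h$ with $\chi(h)=j$. Each element of the slab is uniquely $h\kappa t^i$ with $\kappa\in K$ and $0\leq i<L$. Keep this element if $\kappa\in\Omega_j$. Here the $\Omega_j$ are independent copies of the random subset of $K$ given by fragility for the finite set
\[
K\cap\{t^ist^{-i'}\mid s\in S,\ 0\leq i,i'<L\}.
\]
The law of the result does not depend on the choices of $h$, so it is $\Gamma$-invariant. Its density can be made arbitrarily close to $1$. Its treewidth is bounded by \eqref{eq:tw}, applied to the map $h\kappa t^i\mapsto\kappa$.
\end{proof}

\subsection{Percolation on planar ribbon graphs}

\begin{lem}\label{epstein}
Let $P$ be a connected ribbon graph of genus zero and degree at most $d$, and let $\Delta$ be a group of ribbon automorphisms. There are a homomorphism $\rho:\Delta\to\PSL$ and a $\rho$-equivariant map $v\mapsto p_v$ from $VP$ to $\HH$ such that:
\begin{enumerate}
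\item adjacent vertices have images at distance at most $C_1$;
\item each ball of radius $t$ contains $p_v$ for at most $C_2e^{2t}$ vertices $v$.
\end{enumerate}
The constants $C_1$ and $C_2$ depend only on $d$.
\end{lem}

\begin{proof}
We may assume that $P$ has an edge. Replace a vertex of degree $m$ by a regular Euclidean $4m$-gon with unit sides. Replace the edges by unit squares, attached to every fourth side in the given cyclic order. The interior $\mathcal S$ of the result is a Riemann surface of genus zero on which $\Delta$ acts conformally.

By Koebe's uniformization theorem, $\mathcal S$ is conformally a plane domain. Maskit \cite{M2} proved that every plane domain is conformally equivalent to one all of whose conformal automorphisms are M\"obius maps. So there is an injective holomorphic map $\varphi:\mathcal S\to\widehat{\mathbb C}$ that is equivariant for a homomorphism $\rho:\Delta\to\PSL$.

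Let $z$ be a Euclidean coordinate centered in the polygon of $v$, and let $U_v=\{|z|<1/2\}$. Let $g_v$ be the M\"obius map with the same $2$-jet as $\varphi$ at $z=0$. Put $p_v=g_v(p_*)$, where $p_*$ is the point at height $1$ above $0$ in the upper half-space. The coordinate is unique up to rotation, and rotations fix $p_*$. Hence $p_v$ is well defined and equivariant.

By Koebe's distortion theorem, the injective meromorphic functions on a simply connected domain with a prescribed nondegenerate $2$-jet at one point form a compact family. For an edge $\{u,v\}$, apply this to $g_u^{-1}\varphi$ on the interior of the union of the two polygons and the square. Only finitely many such domains occur, so $g_u^{-1}g_v$ lies in a compact set depending only on $d$. This proves (i).

By the same compactness, $g_v^{-1}\varphi(U_v)$ contains a fixed disc about $0$. Thus $\varphi(U_v)$ has visual measure at least a constant $c>0$ from $p_v$, and at least $ce^{-2t}$ from any point within distance $t$ of $p_v$. The sets $\varphi(U_v)$ are disjoint, which proves (ii).
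\end{proof}

\begin{prop}\label{perc}
For all $d$ and $\varepsilon>0$ there is $k$ such that, for $P$ and $\Delta$ as in Lemma \ref{epstein}, there is a $\Delta$-invariant random set $\omega\subset VP$ with $\tw P[\omega]\leq k$ and $\PP(v\in\omega)\geq1-\varepsilon$ for every $v$.
\end{prop}

\begin{proof}
Fix a closed oriented hyperbolic $3$-manifold $\Gamma\backslash\HH$ that fibers over the circle \cite{Jo}. Fix a bounded Borel set $D$ whose $\Gamma$-translates partition $\HH$. Let $\Omega\subset\Gamma$ be given by Lemma \ref{fragile} for $\varepsilon$ and the finite set
\[
S=\{g\in\Gamma\mid\operatorname{dist}(D,gD)\leq C_1\}.
\]
Independently, choose $\alpha$ according to normalized Haar measure on a fundamental domain for $\Gamma\backslash\PSL$. The law of $\Omega$ is $\Gamma$-invariant and Haar measure on $\Gamma\backslash\PSL$ is right-invariant. Hence the law of the set $\alpha^{-1}(\Omega D)\subset\HH$ is $\PSL$-invariant. This set contains each given point with probability at least $1-\varepsilon$.

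Put $\omega=\{v\mid \alpha p_v\in\Omega D\}$, and send $v\in\omega$ to the element $g\in\Omega$ with $\alpha p_v\in gD$. By Lemma \ref{epstein}, this map sends adjacent vertices to equal or $S$-adjacent elements, and its fibers are bounded in terms of $d$. Now apply \eqref{eq:tw}.
\end{proof}

\section{A handlebody with a gap for cocycles}\label{sec4}

\subsection{The construction}\label{sec4.1}
Let $W$ be the prism over a $17$-gon. It has an upper cycle $(u_i)$ and a lower cycle $(v_i)$, indexed by $\Z/17$, and vertical edges $u_iv_i$. It is simple, cubic and $3$-connected. Draw $W$ on the boundary of a ball, and replace each vertex by a small disc. Call the three edge-ends at each disc $L$, $R$ and $V$ (left, right and vertical).

Attach $17$ one-handles to these discs, each carrying three parallel arcs. In the following table $i\in\{0,4,8,12\}$, and the right column lists the ends at the second disc that are joined to $L,R,V$ at the first.
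\[
\begin{array}{c|c}
\text{handle}&\text{images of }(L,R,V)\\\hline
u_{i+1}\to u_{i+3}\ \text{ and }\ u_{i+2}\to u_{i+4}&(R,L,V)\\
v_{i+1}\to v_{i+2}&(L,V,R)\\
v_{i+3}\to v_{i+4}&(V,R,L)\\
u_0\to v_0&(V,L,R)
\end{array}
\]
Each bijection reverses the cyclic order, so the result is an orientable handlebody $H$.

The arcs and the edges of $W$ form a single simple closed curve $\gamma\subset\partial H$. To check this, consider the block of columns $1,\dots,4$; the other three blocks are identical. The strand entering at the upper left traverses
\[
u_3u_4,\quad u_2u_3,\quad u_1u_2
\]
and leaves at the upper right. The strand entering at the lower left traverses
\[
v_2v_1,\quad v_2u_2,\quad u_4v_4,\quad v_3v_2,\quad v_1u_1,\quad u_3v_3,\quad v_4v_3
\]
and leaves at the lower right. Column $0$ exchanges the two strands and uses its vertical edge.

The group $F=\pi_1(H)$ is free on the set $S$ of handles. All base points will lie on the ball, so we suppress them. The curve $\gamma$ reads a cyclically reduced word of length $51$ whose Whitehead graph is $W$. Let $t\in S$ be the handle $u_0\to v_0$. Its exponent sum in $\gamma$ is odd.

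Each of the eight handles between upper vertices joins two corners of the upper face of $W$. It therefore carries a loop that is based in this face and is disjoint from $\gamma$. Thickening such loops gives three disjoint subsurfaces of $\partial H\setminus\gamma$:
\begin{itemize}
\item for $j=1,2$, a one-holed torus $T_j$, with loops $a_j,b_j\in S$ through the two upper handles of block $j$;
\item a surface $\Sigma_0$, with loops $x_1,x_2\in S$ through the upper handles of block $3$, and a loop $x_3\in S$ through one upper handle of block $4$.
\end{itemize}
Thus $\Sigma_0$ is a one-holed torus with one band added. Moreover,
\begin{equation}\label{eq:product}
H\text{ is }\Sigma_0\times[0,1]\text{ with one-handles attached away from }\Sigma_0=\Sigma_0\times\{0\}.
\end{equation}

A graph in a closed surface does not separate it if its first $\Z_2$-homology injects. The seven loops above and $\gamma$ are independent in $H_1(H;\Z_2)$, so the complement of $\gamma\cup T_1\cup T_2\cup\Sigma_0$ is connected. We can therefore add to $T_1$ a band, with prescribed feet, that crosses $\gamma$ exactly once and avoids $T_2\cup\Sigma_0$. The new loop has odd intersection with $\gamma$, unlike the earlier ones, so the complement is still connected. Add such a band to $T_2$ as well, disjoint from the first.

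With suitable feet and orientations of the loops, we obtain embeddings $\theta_1,\theta_2:\Sigma_0\to\partial H$ whose images are disjoint from each other and from $\Sigma_0$. The map $\theta_j$ sends $x_1,x_2$ to $a_j,b_j$, and sends $x_3$ to a loop that crosses $\gamma$ once.

Let $\tau$ be the Dehn twist supported in a thin annulus about $\gamma$. Put $\psi_j=\tau^N\theta_j$ and $\Sigma_j=\psi_j(\Sigma_0)$. The surfaces $\Sigma_0,\Sigma_1,\Sigma_2$ are disjoint, and on fundamental groups $\psi_j$ is given by
\[
x_1\mapsto a_j,\qquad x_2\mapsto b_j,\qquad x_3\mapsto w_j=y_j\gamma^{\pm N}z_j,
\]
where $y_j,z_j\in F$ do not depend on $N$. Let $C$ be the larger of the two word lengths $|y_j|+|z_j|$, and fix
\[
N=200(C+24).
\]
The exponent sum of $t$ in $w_j$ is then nonzero. So $a_j,b_j,w_j$ are independent in the abelianization of $F$, and hence freely generate a free group. In particular, $\psi_j$ is injective on $\pi_1$.

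\subsection{An isoperimetric inequality}
For $A\subset F$ and $g\in F$, let $\|A\|_g$ be the number of $h\in F$ such that exactly one of $h$ and $hg$ lies in $A$. Put $\|A\|_S=\sum_{s\in S}\|A\|_s$. The next proof uses Whitehead graphs as in the theory of line patterns \cite{CM}.

\begin{lem}\label{iso}
If $\|A\|_S<\infty$, there is a finite set $E\subset F$ with $N\|A\triangle E\|_S\leq68\|A\|_{\gamma^N}$.
\end{lem}

\begin{proof}
The set $A$ colors the ends of the Cayley tree with two colors. Each coset $g\langle\gamma\rangle$ determines a \textit{line}, namely the bi-infinite path through it that reads powers of $\gamma$. At any vertex, the $34$ edges correspond to the vertices of $W$, and the lines through the vertex correspond to the edges of $W$.

Let $\Phi$ be the number of lines whose two ends have different colors. Along such a line, each of the $N$ cosets of $\langle\gamma^N\rangle$ changes color at least once. Thus $\|A\|_{\gamma^N}\geq N\Phi$, and it suffices to find $E$ with $\|A\triangle E\|_S\leq68\Phi$.

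This is trivial if all ends have one color. Otherwise, let $Q$ be a minimal nonempty finite subtree such that in each component of its complement all ends have one color. Call these components \textit{branches}. Call a vertex of $Q$ \textit{mixed} if it has degree at most $2$ in $Q$ and is adjacent to branches of both colors. By minimality, every vertex of degree at most $1$ is mixed. Call a vertex \textit{plain} if it has degree $2$ and is not mixed, and give it the color of its branches. Let $n_1$ be the number of mixed vertices, and $n_2$ the number of edges joining plain vertices of different colors.

Since $W$ is $3$-connected, each mixed vertex lies on a line that joins two of its branches of different colors. This line meets $Q$ only in that vertex.

An edge counted by $n_2$ lies on three lines. Since $W$ is simple, at most one of them continues in $Q$ beyond each endpoint. So one of them meets $Q$ only in that edge, and its ends have different colors. All these lines are distinct, so $\Phi\geq n_1+n_2$.

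Color the vertices of each branch by the color of its ends, and color the non-plain vertices of $Q$ arbitrarily. This defines a set $A\triangle E$ with $E$ finite. The tree $Q$ has no more vertices of degree at least $3$ than leaves, so at most $2n_1$ of its vertices are not plain. Hence $\|A\triangle E\|_S\leq34\cdot2n_1+n_2\leq68\Phi$.
\end{proof}

\subsection{The gap}

\begin{prop}\label{gap}
There is $\sigma>0$ such that every cocycle $c$ of the Bernoulli action of $F$ with $|c|_S\leq\sigma$ satisfies
\[
|c|_{\{a_j,b_j,w_j\}}\geq2|c|_S\qquad(j=1,2).
\]
\end{prop}

\begin{proof}
Let $p_0$ be given by Lemma \ref{sparse} for $R=51N$ and $\eta=10^{-6}$, and put $\sigma=p_0/2$. We may assume that $|c|_S>0$. After adding a coboundary, we may also assume that $\|c\|_S\leq2|c|_S$. We first show that
\begin{equation}\label{eq:power}
\|c\|_{\gamma^N}\geq\frac N{200}\|c\|_S.
\end{equation}

The set $Y=\{x\mid c(x,s)=1\text{ for some }s\in S\}$ has measure at most $\|c\|_S\leq p_0$. Take $Y_0$ from Lemma \ref{sparse}. Define a cocycle $c_0$ by $c_0(x,s)=1_{Y_0}(x)c(x,s)$ for $s\in S$. Then $\|c+c_0\|_S\leq17\eta\|c\|_S$.

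Let $K$ be one of the finite components of $Y_0$ in Lemma \ref{sparse}(ii). The edges $(x,xs)$ with $x\in K$ and $c_0(x,s)=1$ form the boundary of a subset $A_K$ of the orbit, because the orbit is a tree. Choose, in a Borel way, a finite set $E_K$ that minimizes $\|A_K\triangle E_K\|_S$. Then
\[
|E_K|\leq\|E_K\|_S\leq2\|A_K\|_S\leq34|K|.
\]
By mass transport, almost every point lies in only finitely many sets $E_K$. So $f_0=\sum_K1_{E_K}$ is a well-defined $\Z_2$-valued function.

A path reading $\gamma^N$ has length $R$, so it meets the boundary of at most one $A_K$. Write $K(x)$ for the component of $x\in Y_0$. Mass transport and Lemma \ref{iso} give
\[
\|c_0\|_{\gamma^N}=\int_{Y_0}\frac{\|A_{K(x)}\|_{\gamma^N}}{|K(x)|}\,d\mu
\geq\frac N{68}\int_{Y_0}\frac{\|A_{K(x)}\triangle E_{K(x)}\|_S}{|K(x)|}\,d\mu
\geq\frac N{68}\|c_0+\delta f_0\|_S.
\]
The last expression is at least $\frac N{68}|c_0|_S$. Therefore
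\[
\|c\|_{\gamma^N}\geq\frac N{68}\Bigl(\frac12-17\eta\Bigr)\|c\|_S-51N\cdot17\eta\,\|c\|_S,
\]
which implies \eqref{eq:power}.

Now drop the index $j$, let $f$ be arbitrary, and put $c'=c+\delta f$. By Lemma \ref{kesten},
\[
\|\delta f\|_w\leq8\|\delta f\|_{\{a,b\}}\leq8\|c'\|_{\{a,b\}}+8\|c\|_S.
\]
Since $w=y\gamma^{\pm N}z$, we obtain
\[
\|c\|_{\gamma^N}\leq\|c'\|_w+\|\delta f\|_w+C\|c\|_S\leq8\|c'\|_{\{a,b,w\}}+(C+8)\|c\|_S.
\]
By \eqref{eq:power} and the choice of $N$, this gives $\|c'\|_{\{a,b,w\}}\geq2\|c\|_S\geq2|c|_S$.
\end{proof}

\section{Proof of the theorems}\label{sec5}

\subsection{Percolations of bounded treewidth}
Every unimodular random graph is realized by a pmp graph, so Theorem \ref{thmA} follows from the next statement.

\begin{thm}\label{thmApmp}
Let $k=k(d,\varepsilon)$ be as in Proposition \ref{perc}. Every locally finite pmp planar graph $G$ on $(X,\mu)$ has a percolation $\omega$ with $\tw G[\omega]\leq k$ and
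\[
\int_X\PP(x\notin\omega)\,d\mu(x)\leq\varepsilon+\mu\{x\mid\deg x>d\}.
\]
\end{thm}

\begin{proof}
We may exclude the vertices of degree greater than $d$ from $\omega$, delete their edges, and treat the resulting components independently. So assume that all degrees are at most $d$.

Mark the vertices by themselves, regarding $X$ as a subset of $[0,1]$. Add a ribbon structure of genus zero by Theorem \ref{facts}(iii). By Theorem \ref{facts}(iv), the resulting network is a local limit of finite networks $B_n$. After changing a vanishing proportion of the vertices, each $B_n$ is a ribbon graph of degree at most $d$. For every $R$, the proportion of vertices whose $R$-ball has genus zero tends to $1$.

Let $r_n\to\infty$ slowly, and apply Lemma \ref{cover} with $r=r_n$ to each component of $B_n$. Pull the marks back to the coverings. On each covering, take the percolation of Proposition \ref{perc}, with $\Delta$ the deck group. Root the result at a lift of a uniformly random vertex of $B_n$.

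These networks are unimodular, since $\Delta$ acts freely with finite quotient and preserves the law of the percolation. Without the percolation, they converge to the original network. By compactness, a subsequence converges together with the percolation. Unimodularity, the bound on the probability that the root is omitted, and the treewidth bound on finite subgraphs all pass to the limit.
\end{proof}

\begin{cor}\label{corA}
For $G$ as above, $\cR_G$ has an extension that is an increasing union of treeable subrelations.
\end{cor}

\begin{proof}
Take independent percolations $\omega_n$, each of bounded degree and finite treewidth, that omit the root with probability at most $2^{-n}$. In the extension they define, let $\cR_n$ be generated by the graph induced on $\bigcap_{m\geq n}\omega_m$. Each $\cR_n$ is treeable by Theorem \ref{facts}(ii). By the Borel--Cantelli lemma, almost every edge lies in $\cR_n$ for all large $n$.
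\end{proof}

\subsection{Bernoulli actions that are not treeable}
Let $F_1,F_2,\dots$ be copies of $F$, with bases $S_1,S_2,\dots$. Write $g^{(n)}$ for the copy of $g\in F$ in $F_n$. For $\xi\in\{1,2\}^{\mathbb N}$, let $\Lambda_\xi$ be the amalgamated product of the groups $F_n$ along
\begin{equation}\label{eq:amalgam}
x_1^{(n)}=a_{\xi_n}^{(n+1)},\qquad x_2^{(n)}=b_{\xi_n}^{(n+1)},\qquad x_3^{(n)}=w_{\xi_n}^{(n+1)}\qquad(n\geq1).
\end{equation}
Both sides freely generate free groups of rank $3$, so every $F_n$ embeds in $\Lambda_\xi$.

\begin{thm}\label{nontree}
For every $\xi$, the Bernoulli action of $\Lambda_\xi$ is not treeable.
\end{thm}

\begin{proof}
The three elements in \eqref{eq:amalgam} belong to $S_n$. So Proposition \ref{gap}, applied to $F_{n+1}$, shows that every cocycle $c$ satisfies
\begin{equation}\label{eq:step}
|c|_{S_{n+1}}\leq\sigma\quad\Longrightarrow\quad|c|_{S_{n+1}}\leq\tfrac12|c|_{S_n}.
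\end{equation}

Suppose that $T$ is a treeing of the orbit relation. For a Borel set $J$ of edges of $T$, let $c_J(x,g)$ be the parity of the number of edges of $J$ on the $T$-path from $x$ to $xg$. This is a cocycle.

Put $\varepsilon=\min\{\sigma,1/200\}$ and $\Lambda_m=\langle F_1,\dots,F_m\rangle$. Let $J_m$ be the set of edges of $T$ whose endpoints lie in different $\Lambda_m$-orbits. The sets $J_m$ decrease to the empty set, and $T$-paths are finite. So we can fix $m$ such that
\begin{equation}\label{eq:small}
\|c_J\|_{S_1}\leq\varepsilon\qquad\text{for every Borel }J\subset J_m.
\end{equation}

The intersection $F_{m+1}\cap\Lambda_m$ has rank $3$, so some $g\in S_{m+1}$ lies outside $\Lambda_m$. For almost every $x$, the path from $x$ to $xg$ uses an edge of $J_m$. Choose a finite Borel partition of $J_m$ so fine that, for a set of $x$ of measure at least $2/3$, the edges of $J_m$ on this path lie in distinct pieces. Let $J$ be a union of pieces, each included independently with probability $1/2$. The expected value of $\|c_J\|_g$ is at least $1/3$. Hence we can fix $J\subset J_m$ with
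\begin{equation}\label{eq:large}
\|c_J\|_g\geq1/3.
\end{equation}

Label the edges of $J$ by a Borel injection into $(0,1]$. For $0\leq u\leq1$, let $J(u)$ consist of the edges with label at most $u$, and put $q_n(u)=|c_{J(u)}|_{S_n}$. Paths are finite, and a given edge lies on the path from $x$ to $xs$ for only countably many $x$. Hence each $q_n$ is continuous, and $q_n(0)=0$.

We claim that $q_n\leq2^{1-n}\varepsilon$ on $[0,1]$. For $n=1$ this is \eqref{eq:small}. If it holds for $n$, then $q_{n+1}$ never takes the value $\sigma$, by \eqref{eq:step}. By continuity $q_{n+1}<\sigma$ throughout, and \eqref{eq:step} gives $q_{n+1}\leq2^{-n}\varepsilon$.

Now let $c=c_J$. By the claim at $u=1$, there are functions $f_n$, with $f_1=0$, such that $\|c+\delta f_n\|_{S_n}\leq2^{2-n}\varepsilon$. The elements $x_1^{(n)}$ and $x_2^{(n)}$ belong to both $S_n$ and $S_{n+1}$. So Lemma \ref{kesten} gives
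\[
\|\delta(f_n+f_{n+1})\|_g\leq8\,(2^{2-n}+2^{1-n})\varepsilon=48\cdot2^{-n}\varepsilon.
\]
Summing over $n\leq m$, we get $\|\delta f_{m+1}\|_g\leq48\varepsilon$. Since $g\in S_{m+1}$, it follows that $\|c\|_g\leq50\varepsilon\leq1/4$. This contradicts \eqref{eq:large}.
\end{proof}

\subsection{The planar graph}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $M_1=H$. Form $M_{n+1}$ from a new copy of $H$ and two copies of $M_n$, by gluing the surface $\Sigma_0$ of the $j$-th copy to $\Sigma_j\subset H$ along $\psi_j$. The surface $\Sigma_0$ of $M_{n+1}$ is that of the new copy of $H$.

For $\xi\in\{1,2\}^{\mathbb N}$, regard $M_n$ as the $\xi_n$-th copy in $M_{n+1}$, and let $M_\xi=\bigcup_nM_n$. This $3$-manifold is a union of copies of $H$, which we call \textit{pieces}. They are indexed by a one-ended tree in which each piece of height greater than $1$ has two children. By van Kampen's theorem, $\pi_1(M_\xi)$ is the corresponding tree of amalgams. The ray starting at $M_1$ gives a subgroup isomorphic to $\Lambda_\xi$.

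Gluing $\Sigma_0\times[0,1]$ to $H$ along $\Sigma_j$ only adds a collar. So by \eqref{eq:product} and induction, $M_n$ is $\Sigma_0\times[0,1]$ with one-handles attached away from $\Sigma_0\times\{0\}$. In particular, $\partial M_n\setminus\Sigma_0$ is connected, and its fundamental group surjects onto $\pi_1(M_n)$. The boundary $\partial M_\xi$ is the increasing union of these surfaces. Hence the boundary $\mathcal S_\xi$ of the universal cover of $M_\xi$ is connected. It has genus zero, because two closed curves on the boundary of a simply connected $3$-manifold have even intersection number.

Triangulate $\partial H$ so that $\Sigma_0,\Sigma_1,\Sigma_2$ are full subcomplexes and the maps $\psi_j$ are simplicial; we may take these maps piecewise linear. Use this triangulation on every piece. It induces triangulations of $\partial M_\xi$ and $\mathcal S_\xi$ of uniformly bounded degree. The $1$-skeleton of $\mathcal S_\xi$ is a connected planar graph.

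It remains to produce an invariant probability measure. Assign each vertex of $\partial M_\xi$ to the lowest piece containing it. A surface $\partial M_\xi$ with a root vertex is described by a triple $(n,v,\zeta)$. Here $n$ is the height of the piece of the root, $v$ is the position of the root in that piece, and $\zeta\in\{1,2\}^{\mathbb N}$ records which child the piece and each of its ancestors is.

Give the space $Z$ of such triples the measure that is $2^{-n}$ times the uniform measure in $\zeta$, for each $(n,v)$. This measure is finite. It is preserved by moving the root, since passing to the parent replaces $(n,j\zeta')$ by $(n+1,\zeta')$. We normalize it. The homotopy classes in $M_\xi$ of paths between vertices then form a pmp groupoid over $Z$, with isotropy groups $\pi_1(M_\xi)$.

Let $(X,\mu)$ be the Bernoulli extension of this groupoid. A point of $X$ consists of $z\in Z$ and independent uniform labels on the arrows starting at $z$. These arrows are the vertices of $\mathcal S_\xi$, rooted at a lift of the root. Let $G$ join two points of $X$ if they differ by moving the root along an edge. The labels are almost surely distinct, so each component of $G$ is a copy of the $1$-skeleton of some $\mathcal S_\xi$. Thus $G$ is a pmp planar graph of bounded degree.

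The pairs in $\cR_G$ with the same image in $Z$ form a subrelation. On the fiber over $z$, it is the orbit relation of the Bernoulli action of $\pi_1(M_\xi)$. Suppose that $\cR_G$ is $\mu$-treeable. By Theorem \ref{facts}(i) and Fubini's theorem, this Bernoulli action is treeable for almost every $z=(1,v,\xi)$. By Theorem \ref{facts}(i) again, so is its restriction to $\Lambda_\xi$. This contradicts Theorem \ref{nontree}.
\end{proof}

\subsection{A treeable action}
We eliminate generators along an order, in the manner of Magnus. Compare the computation of the cost of one-relator groups by Poulin and Wr\'obel \cite{PW}.

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\Lambda=\Lambda_\xi$ with $\xi=(1,1,\dots)$, and write $w$ for the reduced word $w_1$. By Theorem \ref{nontree}, we only need to find a treeable free pmp action.

Use the first two relations in \eqref{eq:amalgam} to identify generators. Then $\Lambda$ has generators $\bigcup_nS_n$ and relations $x_3^{(n-1)}=w^{(n)}$ for $n\geq2$. In a free action, each orbit carries a copy of the simply connected Cayley complex. Its \textit{cell of level $n$ at $x$} is bounded by the $x_3^{(n-1)}$-edge from $x$ and the $w^{(n)}$-path from $x$. Recall that $t$ occurs in $w$. Edges labelled $t^{(n)}$ occur only in cells of level $n$.

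Let $\Pi\subset F$ be the set of prefixes of $w$. Free groups are residually torsion-free nilpotent, so $F$ has a torsion-free nilpotent quotient $A$ into which $\Pi$ injects. Fix a left-invariant order on $A$. Among the $p\in\Pi$ with $pt\in\Pi$, let $p_*$ be the one with the largest image in $A$.

Fix a free pmp action of $A$ on a space $Z$. For each $n\geq2$, regard it as an action of $F_n$ and co-induce it to $\Lambda$. Let $X$ be the product of these actions and the Bernoulli action. This is a free pmp action of $\Lambda$, with $F_n$-equivariant factor maps $\pi_n:X\to Z$.

The orbit relation on $Z$ is hyperfinite \cite{OW}. Given $\eta_n>0$, it therefore has a subrelation, with classes of size at most some $m_n$, such that the points $\pi_n(xp^{(n)})$, $p\in\Pi$, lie in one class for all $x$ outside a set of measure $\eta_n$. Call the cell of level $n$ at $x$ \textit{tame} if they do, and \textit{wild} otherwise.

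Give each cell a \textit{pivot} edge. For a tame cell it is the $t^{(n)}$-edge starting at $xp_*^{(n)}$. For a wild cell it is the $x_3^{(n-1)}$-edge starting at $x$. The pivot occurs exactly once on the boundary of its cell, and distinct cells have distinct pivots. Say that a cell \textit{depends} on another cell if its boundary contains the pivot of that cell.

A cell of level $n$ can depend only on tame cells of level $n$ and on wild cells of level $n+1$. Suppose that one tame cell depends on another of the same level. Then the initial points of their pivots have $\pi_n$-images in the same finite class, and the second is smaller in the order that $A$ induces on its orbits. So a chain of dependencies never decreases in level, and contains at most $m_n+1$ cells of level $n$.

Consequently there is a finite set $E_n\subset\Lambda$, determined by $m_2,\dots,m_n$, with the following property. A chain from a cell of level at most $n$ at $x$ can enter level $n+1$ only through a wild cell at a point of $xE_n$. Choose the parameters inductively so that $|E_n|\eta_{n+1}\leq2^{-n}$. Then almost surely the chains from any given cell reach only finitely many levels, so there is no infinite chain.

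Let $T$ be the Borel graph of all edges that are not pivots. By well-founded induction, map each pivot to the image of the rest of the boundary of its cell. This extends over the cells to a retraction of the Cayley complex of each orbit onto $T$. A retract of a connected, simply connected complex is connected and simply connected. Hence $T$ is a treeing of the orbit relation.
\end{proof}

\end{document}
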